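\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The rate of periodic approximation]{The exact rate of periodic approximation\\ in ergodic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a H\"older function over a hyperbolic system, let $E_N$ be the difference between the maximal ergodic average and the best average over periodic orbits of period at most $N$. We show that $\sum_N 1/(N\log(1/E_N))$ converges. Conversely, any non-increasing null sequence for which this series converges is eventually a lower bound for the error of some Lipschitz function. This determines the worst possible rates in a question of Hunt, Ott and Yuan, and gives the optimal form of the Bressaud--Quas closing lemma. We also prove that the series converges for the maximal Lyapunov exponent of H\"older matrix cocycles, with no assumption of fiber bunching, irreducibility or invertibility.
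\end{abstract}

\maketitle

\section{Introduction}

Ergodic optimization is concerned with the orbits along which the time average of a function is as large as possible. Let $T\colon X\to X$ be a continuous map of a compact metric space $(X,d)$. For a continuous function $f\colon X\to\mathbb R$ put $S_nf=\sum_{i=0}^{n-1}f\circ T^i$. The {\it maximal ergodic average} of $f$ is
\[\beta(f)=\max_\mu\int f\,d\mu=\lim_{n\to\infty}\frac1n\max_{x\in X}S_nf(x),\]
where $\mu$ ranges over the $T$-invariant Borel probability measures. A measure attaining the maximum is called {\it maximizing}. See \cite{Jen19} for a survey.

The most direct way to estimate $\beta(f)$ is to inspect periodic orbits of low period. The {\it error} of this procedure is
\[E_N(f)=\beta(f)-\sup\left\{\frac{S_pf(x)}{p}\colon T^px=x,\ 1\leq p\leq N\right\}.\]
For hyperbolic systems, periodic measures are dense among invariant measures \cite{Sig70}, and so $E_N(f)\to0$. Following the numerical work of Hunt and Ott \cite{HO96}, Yuan and Hunt \cite{YH99} asked how fast this convergence is when $f$ is regular. Collier and Morris \cite{CM08} found a H\"older function for which it is slower than stretched exponential. Bressaud and Quas \cite{BQ07} proved that
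\begin{equation}\label{BQ}E_N(f)=o(N^{-s})\quad\text{for every }s>0,\end{equation}
and gave examples in which the error does not decay much faster. Their proof rests on a closing lemma for compact invariant sets. This lemma later entered Contreras' theorem on generic periodic optimization \cite{Con16}, and was used to extend \eqref{BQ} to the joint spectral radius \cite{Mor10a} and to strongly fiber-bunched cocycles \cite{BG19}. For the approximation of $\beta(f)$ from above by $\max S_nf/n$, optimal rates were recently found by Jenkinson and Zhao \cite{JZ26}.

These results do not tell us which superpolynomial rates actually occur. We answer this by a necessary and sufficient condition, which is strictly stronger than \eqref{BQ} (theorems~\ref{mainthm} and~\ref{closing-thm}). We then show that the same condition is satisfied in the optimization of Lyapunov exponents of H\"older matrix cocycles (theorem~\ref{cocycle-thm}).

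\subsection{Periodic approximation for Birkhoff averages}
We say $(X,T)$ is {\it hyperbolic} if $X$ is infinite and $T$ is one of the following: an irreducible subshift of finite type, one-sided or two-sided; the restriction of a $C^1$ diffeomorphism of a closed manifold to a transitive locally maximal hyperbolic set; a $C^1$ expanding map of a closed connected manifold. We refer to the last two as the {\it smooth cases}. Shift spaces carry the left shift $\sigma$ and the metric $d(x,y)=\exp(-\min\{|i|\colon x_i\neq y_i\})$.

We use only two classical properties of hyperbolic systems:
\begin{itemize}
\item[(H1)] there are a two-sided subshift of finite type $\Sigma$ and a H\"older surjection $\pi\colon\Sigma\to X$ with $\pi\circ\sigma=T\circ\pi$;
\item[(H2)] $T$ is Lipschitz, and there are an irreducible subshift of finite type $\Sigma$ with positive entropy, one-sided or two-sided, and a continuous injection $\iota\colon\Sigma\to X$ with $\iota\circ\sigma=T\circ\iota$.
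\end{itemize}
The first comes from a Markov partition. The second comes from shadowing near a periodic orbit and an orbit homoclinic to it. See \cite{Bow75,KH95,PU10}.

\begin{definition}
A non-increasing sequence $(\varepsilon_N)_{N\geq N_0}$ of non-negative reals converging to $0$ is {\it admissible} if
\[\sum_{N}\frac{1}{N\log(1/\varepsilon_N)}<\infty.\]
The sum is over all sufficiently large $N$, and a term with $\varepsilon_N=0$ is read as $0$.
\end{definition}

\begin{thm}\label{mainthm}
Let $(X,T)$ be hyperbolic.
\begin{itemize}
\item[(a)] For every H\"older function $f\colon X\to\mathbb R$, the sequence $(E_N(f))$ is admissible.
\item[(b)] For every admissible sequence $(\varepsilon_N)$, there is a Lipschitz function $f$ with a unique maximizing measure such that $E_N(f)\geq\varepsilon_N$ for all sufficiently large $N$. In the smooth cases, $f$ can be taken to be the restriction of a $C^\infty$ function.
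\end{itemize}
\end{thm}

Theorem~\ref{mainthm} has a geometric counterpart. For a non-empty compact set $Z\subset X$ with $T(Z)\subset Z$, put
\[\delta_N(Z)=\inf\left\{\max_{0\leq i<p}d(T^ix,Z)\colon T^px=x,\ 1\leq p\leq N\right\}.\]
The Bressaud--Quas closing lemma \cite{BQ07}, \cite[section~A.6]{BG19} asserts that $\delta_N(Z)=o(N^{-s})$ for every $s>0$. Its optimal form is as follows.

\begin{thm}\label{closing-thm}
Let $(X,T)$ be hyperbolic.
\begin{itemize}
\item[(a)] For every non-empty compact set $Z\subset X$ with $T(Z)\subset Z$, the sequence $(\delta_N(Z))$ is admissible.
\item[(b)] For every admissible sequence $(\varepsilon_N)$, there is such a set $Z$, carrying only one invariant probability measure, with $\delta_N(Z)\geq\varepsilon_N$ for all sufficiently large $N$.
\end{itemize}
\end{thm}

In both theorems we prove (a) under (H1) alone, and (b) under (H2) alone. The criterion places the threshold near $N^{-\log\log N}$.

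\begin{cor}\label{rate-cor}
Let $(X,T)$ be hyperbolic.
\begin{itemize}
\item[(a)] For every H\"older function $f$ and every $K>0$, we have $E_N(f)\leq N^{-K\log\log N}$ for infinitely many $N$.
\item[(b)] For every $\eta>0$, there is a Lipschitz function $f$ such that $E_N(f)\geq N^{-(\log\log N)^{1+\eta}}$ for all sufficiently large $N$.
\item[(c)] If $a_N>0$ and $a_N=o(N^{-s})$ for every $s>0$, then there is a Lipschitz function $f$ such that $E_N(f)\geq a_N$ for infinitely many $N$.
\end{itemize}
\end{cor}

Statement (c) is in the spirit of the examples in \cite{BQ07}: no single superpolynomial sequence bounds all errors for all large $N$. By (a), however, the error cannot stay that large at all scales.

Both theorems reduce to estimating the least period $g(n)$ of a periodic sequence whose subwords of length $n$ all appear in a given subshift. Bressaud and Quas observed that a short walk in a directed graph without short cycles is determined by its set of vertices. We use their observation to bound $\log(g(n)/n)$ by the mutual information of two adjacent blocks of length $n$, up to an additive constant. These informations, divided by $n$, telescope along the powers of $2$, and this yields
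\[\sum_{k}2^{-k}\log g(2^k)<\infty.\]
For the converse we divide the time axis into blocks of length $2^k$, and reserve $b_k$ places in each block for a binary counter. The counter forces periods to be multiples of $2^{b_k}$, and occupies a set of density $2^{-k}b_k$. There is room for the counters at all large scales precisely when $\sum_k 2^{-k}b_k$ converges.

\subsection{Periodic approximation for Lyapunov exponents}
Let $A\colon X\to M_D(\mathbb C)$ be a continuous map into the $D\times D$ matrices, and put $A^n(x)=A(T^{n-1}x)\cdots A(x)$. Let $\|\cdot\|$ denote the Euclidean operator norm and $\rho$ the spectral radius. The {\it maximal Lyapunov exponent} of $A$ is
\[\beta(A)=\lim_{n\to\infty}\frac1n\log\max_{x\in X}\|A^n(x)\|=\inf_{n\geq1}\frac1n\log\max_{x\in X}\|A^n(x)\|.\]
If $\beta(A)>-\infty$, we put
\[E_N(A)=\beta(A)-\sup\left\{\frac{\log\rho(A^p(x))}{p}\colon T^px=x,\ 1\leq p\leq N\right\}\in[0,\infty].\]

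\begin{thm}\label{cocycle-thm}
Let $(X,T)$ be hyperbolic, or more generally satisfy {\rm (H1)}. For every H\"older map $A\colon X\to M_D(\mathbb C)$ with $\beta(A)>-\infty$, the error $E_N(A)$ is finite for all sufficiently large $N$, and the sequence $(E_N(A))$ is admissible.
\end{thm}

This is optimal by theorem~\ref{mainthm}(b), as one sees by taking $A$ to be $e^f$ times the identity. The theorem also holds for endomorphisms of H\"older vector bundles, since such a bundle becomes trivial when pulled back to a subshift. In particular, it applies to the derivative of a $C^{1+\alpha}$ diffeomorphism over a hyperbolic basic set.

The convergence $E_N(A)\to0$ follows from the work of Kalinin \cite{Kal11} for invertible matrices and of Backes \cite{Bac17} in general. A superpolynomial rate was obtained by Morris \cite{Mor10a} for products drawn from a finite set of matrices, and by Bochi and Garibaldi \cite{BG19} for invertible cocycles that are strongly fiber-bunched, that is, sufficiently close to conformal. Theorem~\ref{cocycle-thm} removes these restrictions, and strengthens the conclusion in both settings.

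For instance, let $\mathsf A$ be a non-empty finite subset of $M_D(\mathbb C)$ with joint spectral radius
\[\varrho(\mathsf A)=\lim_{n\to\infty}\max\{\|A_n\cdots A_1\|^{1/n}\colon A_i\in\mathsf A\},\]
and put $\varrho_N(\mathsf A)=\max\{\rho(A_p\cdots A_1)^{1/p}\colon A_i\in\mathsf A,\ p\leq N\}$. The Berger--Wang formula \cite{BW92} states that $\varrho_N(\mathsf A)\to\varrho(\mathsf A)$.

\begin{cor}\label{jsr-cor}
The sequence $(\varrho(\mathsf A)-\varrho_N(\mathsf A))$ is admissible. In particular, for every $K>0$ we have $\varrho(\mathsf A)-\varrho_N(\mathsf A)\leq N^{-K\log\log N}$ for infinitely many $N$.
\end{cor}

Indeed, this is trivial if $\varrho(\mathsf A)=0$. Otherwise the difference is at most $\varrho(\mathsf A)E_N(A)$, where $A(x)=x_0$ on the full shift $\mathsf A^{\mathbb Z}$. We do not claim that corollary~\ref{jsr-cor} is optimal among finite sets of matrices.

The proofs in \cite{BG19,Mor10a} use extremal norms, whose construction in \cite{BG19} requires stable and unstable holonomies. These need not exist without fiber bunching. Instead we pass to an exterior power, and show that the growth of a vector is accounted for by times at which the orbit can be closed up with a small relative error. This reduces theorem~\ref{cocycle-thm} to theorem~\ref{mainthm}(a) on a smaller subshift of finite type.

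We treat Birkhoff averages in section~2 and Lyapunov exponents in section~3. The appendix contains elementary computations on admissible sequences.

\section{Rate of approximation for Birkhoff averages}
In section~\ref{girth-sec} we define the girth of a subshift, and in section~\ref{compt-sec} we rewrite admissibility in terms of dyadic scales. We bound the girth from above in section~\ref{upper-sec}, and construct subshifts with large girth in section~\ref{const-sec}. Theorems~\ref{mainthm} and~\ref{closing-thm} are proved in section~\ref{end-sec}.

\subsection{Girth of a subshift}\label{girth-sec}
All subshifts are non-empty and have finite alphabets. For a subshift $Y$, let $\mathcal L_n(Y)$ denote the set of words of length $n$ that appear in points of $Y$. Let $[w]$ denote the cylinder of sequences that carry the word $w$ starting at coordinate $0$.

Let $Y^{(n)}$ be the subshift of finite type consisting of the sequences all of whose subwords of length $n$ belong to $\mathcal L_n(Y)$. The sets $Y^{(n)}$ decrease to $Y$. If $Y$ is contained in a subshift of finite type $\Sigma$, then $Y^{(n)}\subset\Sigma$ for all large $n$.

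\begin{definition}
The {\it girth} $g_Y(n)$ is the least period of a periodic point of $Y^{(n)}$.
\end{definition}

The girth is non-decreasing in $n$. It is finite, since every point of $Y$ contains two occurrences of some word of length $n$.

\subsection{A lemma on admissible sequences}\label{compt-sec}
The following facts are proved in appendix~\ref{compute-s}.

\begin{lemma}\label{computational}
Let $(\varepsilon_N)_{N\geq N_0}$ be a non-increasing sequence of non-negative reals converging to $0$. For $k\geq0$ put
\[G_k=\min\{N\geq N_0\colon\varepsilon_N\leq\exp(-2^k)\}.\]
Then $(\varepsilon_N)$ is admissible if and only if $\sum_k2^{-k}\log G_k<\infty$. In that case:
\begin{itemize}
\item[(a)] $\varepsilon_N=o(N^{-s})$ for every $s>0$;
\item[(b)] any non-increasing sequence $(\varepsilon_N')$ with $0\leq\varepsilon_N'\leq C\varepsilon_N^\theta$ for some $C,\theta>0$ and all large $N$ is admissible;
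\item[(c)] there are integers $\kappa(k)\in[k/2,k]$ such that $k-\kappa(k)\to\infty$ and $\sum_k2^{-\kappa(k)}\log G_k<\infty$.
\end{itemize}
\end{lemma}

\subsection{Upper bound on the girth}\label{upper-sec}
\begin{prop}\label{upper-prop}
For every subshift $Y$ on $m$ symbols, we have
\[\sum_{k=0}^\infty\frac{\log g_Y(2^k)}{2^k}\leq2\log(2em).\]
\end{prop}

Fix an invariant probability measure $\mu$ on $Y$, and put
\[H_n=-\sum_{w\in\mathcal L_n(Y)}\mu[w]\log\mu[w].\]
The next lemma is an entropy version of the counting argument of Bressaud and Quas \cite{BQ07}; see also \cite[lemma~A.7]{BG19}.

\begin{lemma}\label{entropy-lem}
For all $n\geq1$ we have $\log g_Y(n)\leq1+\log n+2H_n-H_{2n}$.
\end{lemma}

\begin{proof}
Put $I=2H_n-H_{2n}\geq0$ and $q=\lceil g_Y(n)/n\rceil-1$, so that $qn<g_Y(n)\leq(q+1)n$. It suffices to show that $\log(q+1)\leq1+I$. We may assume $q\geq1$.

For $u,v\in\mathcal L_n(Y)$ write $u\to v$ if $\mu[uv]>0$. Let $u_1\to\cdots\to u_q$ be a walk in this graph. There is no arrow $u_j\to u_i$ with $i\leq j$, for otherwise the infinite repetition of $u_i\cdots u_j$ would be a point of $Y^{(n)}$ of period at most $qn<g_Y(n)$. This has two consequences. First, $u_1,\ldots,u_q$ are distinct, because $u_i=u_j$ with $i<j$ would give $u_{j-1}\to u_i$. Second, no other ordering of these words is a walk, because any other ordering places some $u_j$ immediately before some $u_i$ with $i<j$.

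Let $U=(U_1,\ldots,U_q)$ be the Markov chain with initial distribution $\mu[u]$ and transition probabilities $\mu[uv]/\mu[u]$. It is stationary, it is almost surely a walk, and its Shannon entropy is
\[H(U)=H_n+(q-1)(H_{2n}-H_n)=qH_n-(q-1)I.\]
Let $\tau$ be a uniformly distributed permutation of $\{1,\ldots,q\}$ independent of $U$, and put $V=(U_{\tau(1)},\ldots,U_{\tau(q)})$. By the previous paragraph, $V$ determines both $U$ and $\tau$. Each coordinate of $V$ has entropy $H_n$. Hence
\[H(U)+\log q!=H(V)\leq qH_n,\]
and so $qI\geq(q-1)I\geq\log q!$. Since $(q+1)^q/q!=\prod_{j=1}^q(1+1/j)^j\leq e^q$, we obtain $I\geq\log(q+1)-1$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{upper-prop}]
By lemma~\ref{entropy-lem}, the series is at most
\[\sum_{k=0}^\infty\frac{1+k\log2}{2^k}+2\sum_{k=0}^\infty\left(\frac{H_{2^k}}{2^k}-\frac{H_{2^{k+1}}}{2^{k+1}}\right)\leq2+2\log2+2H_1,\]
and $H_1\leq\log m$.
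\end{proof}

\subsection{Construction of subshifts with large girth}\label{const-sec}
We now show that proposition~\ref{upper-prop} is the only limit on the growth of the girth. The construction is of Toeplitz type \cite{JK69}. Letting blocks carry their own coordinates is a familiar device in hierarchical tilings, see e.g., \cite{DRS12}.

\begin{prop}\label{lower-prop}
Let $\Sigma$ be an irreducible subshift of finite type with positive entropy, one-sided or two-sided. Let $(G_k)_{k\geq0}$ be positive integers with $\sum_k2^{-k}\log G_k<\infty$. Then there is a uniquely ergodic subshift $Y\subset\Sigma$ such that $g_Y(2^k)\geq G_k$ for all sufficiently large $k$.
\end{prop}

\begin{proof}
Passing to a higher block presentation shifts the argument of the girth by a constant, and the hypothesis is preserved when $(G_k)$ is replaced by $(G_{k+1})$. So we may assume that $\Sigma$ is defined by a transition matrix. We proceed in four steps.
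\medskip

\noindent{\bf Step~1: code words.}
Fix a symbol $o$ that occurs in $\Sigma$. By a {\it loop} we mean a word $u$ that begins with $o$, contains no other $o$, and is such that $uo$ is allowed in $\Sigma$. Loops can be concatenated freely, and a concatenation is cut back into its loops by the occurrences of $o$. Since $\Sigma$ is irreducible and is not a single periodic orbit, there are two distinct loops $u$ and $v$. Put $w_0=uv$, $w_1=vu$ and
\[c(a,b)=uuu\,v\,w_aw_b\,v\quad\text{for }(a,b)\in\{0,1\}^2.\]
These four {\it code words} are distinct and have a common length $\ell$. In a concatenation of code words, three consecutive loops equal $u$ only at the beginning of a code word. Hence the word $uuuo$ occurs exactly at the beginnings of the code words.
\medskip

\noindent{\bf Step~2: insertion of counters.}
Fix $k_1$ with $2^{k_1}\geq4\ell$. Choose integers $b_k\geq0$, $k\geq1$, such that
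\begin{equation}\label{bk}\sum_{k=1}^\infty 2^{-k}b_k=1\quad\text{and}\quad2^{b_k}\geq G_{k+k_1}\text{ for all large }k.\end{equation}
To do so, start from $\lceil\log_2G_{k+k_1}\rceil$, replace finitely many terms by $0$ so that the weighted sum is less than $1$, and add to the $k$-th term the $k$-th binary digit of the deficit.

Choose pairwise disjoint sets $D_1,D_2,\ldots$ of non-negative integers so that $D_k$ is the union of $b_k$ residue classes modulo $2^k$. This is possible by induction, since the complement of $D_1\cup\cdots\cup D_{k-1}$ consists of $2^k(1-\sum_{j<k}2^{-j}b_j)\geq b_k$ such classes.

We define a sequence $z_i=(z_i',z_i'')\in\{0,1\}^2$, $i\geq0$, as follows. Let $z_0'=0$, and for $i\geq1$ let $z_i'$ be the parity of the $2$-adic valuation $\nu(i)$. For each $k\geq1$ and $q\geq0$, the set $D_k\cap[q2^k,(q+1)2^k)$ has $b_k$ elements. At these places, from left to right, let $z''$ spell the $b_k$ binary digits of the residue of $q$ modulo $2^{b_k}$. Put $z_i''=0$ if $i$ belongs to no $D_k$.

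We claim that for all $k\geq1$ and $0\leq i<j$,
\begin{equation}\label{address}z_i\cdots z_{i+2^{k+1}-1}=z_j\cdots z_{j+2^{k+1}-1}\quad\Longrightarrow\quad i\equiv j\pmod{2^{k+b_k}}.\end{equation}
Assume the two words are equal, and suppose $s=\nu(j-i)<k$. The interval $[i,i+2^{k+1})$ contains an integer $t\equiv2^{s+1}\pmod{2^{s+2}}$. Then $\nu(t)=s+1$ and $\nu(t+j-i)=s$, which contradicts $z'_t=z'_{t+j-i}$. Hence $j-i=h2^k$ for some integer $h$. The same interval contains a whole block $[q2^k,(q+1)2^k)$. Comparing the counter in this block with the counter in its translate by $j-i$ gives $q\equiv q+h\pmod{2^{b_k}}$. This proves \eqref{address}.
\medskip

\noindent{\bf Step~3: estimate of the girth.}
Put $\omega=c(z_0)c(z_1)\cdots$, and let $Y$ be the subshift consisting of the points of $\Sigma$ all of whose subwords appear in $\omega$. Let $k\geq1$, $n=\ell(2^{k+1}+1)$ and $P=\ell2^{k+b_k}$.

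Suppose a word of length $n$ occurs in $\omega$ at positions $i$ and $j$. The occurrence at $i$ contains $2^{k+1}$ consecutive whole code words. Step~1 gives $i\equiv j\pmod\ell$, and then \eqref{address} gives $i\equiv j\pmod P$. So each word in $\mathcal L_n(Y)$ has a well-defined {\it address} in $\mathbb Z/P\mathbb Z$, namely the position of any of its occurrences in $\omega$. For a word in $\mathcal L_{n+1}(Y)$, the address of its last $n$ symbols is one more than the address of its first $n$ symbols. Therefore the period of any periodic point of $Y^{(n+1)}$ is a multiple of $P$. Since $n+1\leq4\ell2^k\leq2^{k+k_1}$, \eqref{bk} gives
\[g_Y(2^{k+k_1})\geq P\geq G_{k+k_1}\quad\text{for all large }k.\]

\noindent{\bf Step~4: unique ergodicity.}
Let $K\geq1$. The integers that are multiples of $2^K$ or lie outside $D_1\cup\cdots\cup D_K$ form a periodic set of density at most
\[\eta_K=2^{-K}+\sum_{k>K}2^{-k}b_k,\]
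by \eqref{bk}. Outside this set, $z$ agrees with a periodic sequence. Hence $\omega$ also agrees with a periodic sequence outside a periodic set of density at most $\eta_K$. For any word $w$, the frequency of $w$ in every sufficiently long subword of $\omega$ is then within $2|w|\eta_K$ of its frequency in that periodic sequence. So the masses given to $[w]$ by two invariant probability measures on $Y$ differ by at most $4|w|\eta_K$. Since $\eta_K\to0$, $Y$ is uniquely ergodic.
\end{proof}

\subsection{Proofs of theorems~\ref{mainthm} and~\ref{closing-thm}}\label{end-sec}
We use the Ma\~n\'e--Conze--Guivarc'h lemma in the following form.

\begin{lemma}[\cite{Bou11,Sav99}, see also \cite{Jen19}]\label{mane}
Let $\Sigma$ be an irreducible two-sided subshift of finite type and let $f\colon\Sigma\to\mathbb R$ be H\"older. There is a H\"older function $h\colon\Sigma\to\mathbb R$ such that $f+h\circ\sigma-h\leq\beta(f)$.
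\end{lemma}

\begin{proof}[Proof of theorem~\ref{closing-thm}{\rm (a)}]
Assume (H1). The set $Y=\bigcap_{n\geq0}\sigma^n(\pi^{-1}Z)$ is a subshift with $\pi(Y)\subset Z$. Since $\pi$ is H\"older and does not increase periods, $\delta_N(Z)\leq C\delta_N(Y)^\theta$ for some $C,\theta>0$, where $\delta_N(Y)$ is computed in $\Sigma$.

For large $k$ we have $Y^{(2^{k+1})}\subset\Sigma$, and each point of $Y^{(2^{k+1})}$ agrees with a point of $Y$ at all coordinates $|i|<2^k$. Hence
\[\delta_N(Y)\leq\exp(-2^k)\quad\text{for }N\geq g_Y(2^{k+1}).\]
By proposition~\ref{upper-prop} and lemma~\ref{computational}, $(\delta_N(Y))$ is admissible. So is $(\delta_N(Z))$ by lemma~\ref{computational}(b).
\end{proof}

\begin{proof}[Proof of theorem~\ref{mainthm}{\rm (a)}]
Assume (H1). Since $\pi$ is onto, $\beta(f\circ\pi)=\beta(f)$, and thus $E_N(f)\leq E_N(f\circ\pi)$. So we may assume $X=\Sigma$. Let $\mu$ be an ergodic maximizing measure. Its support $Z$ is contained in an irreducible component of $\Sigma$. Restriction to this component preserves $\beta(f)$ and does not decrease $E_N(f)$, so we may assume $\Sigma$ is irreducible.

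With $h$ as in lemma~\ref{mane}, the H\"older function $F=\beta(f)-f-h\circ\sigma+h$ is non-negative and satisfies $\int Fd\mu=0$. Hence it vanishes on $Z$, and $F\leq Cd(\cdot,Z)^\theta$ for some $C,\theta>0$. If $\sigma^px=x$ then $\beta(f)-S_pf(x)/p=S_pF(x)/p$. It follows that $E_N(f)\leq C\delta_N(Z)^\theta$, and theorem~\ref{closing-thm}(a) and lemma~\ref{computational}(b) finish the proof.
\end{proof}

\begin{proof}[Proof of theorems~\ref{mainthm}{\rm (b)} and~\ref{closing-thm}{\rm (b)}]
Assume (H2). Let $(\varepsilon_N)$ be admissible, take $G_k$ and $\kappa(k)$ from lemma~\ref{computational}, and put $n_k=2^{\kappa(k)}$. Then $n_k\to\infty$ and $n_k=o(2^k)$. The integers $G_j'=\max(\{1\}\cup\{G_k\colon\kappa(k)=j\})$ satisfy $\sum_j2^{-j}\log G'_j<\infty$. Applying proposition~\ref{lower-prop} to them, we obtain a uniquely ergodic subshift $Y\subset\Sigma$ with
\begin{equation}\label{girth-large}g_Y(n_k)\geq G_k\quad\text{for all large }k.\end{equation}

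Put $Z=\iota(Y)$, and $Z_a=\iota(Y\cap[a])$ for each symbol $a$ appearing in $Y$. Choose $\eta\in(0,1)$ so that the disjoint compact sets $Z_a$ are more than $2\eta$ apart. Let $L>1$ be a Lipschitz constant of $T$, and put $r_k=\eta L^{-n_k}$. Then
\begin{equation}\label{rk}r_k\to0\quad\text{and}\quad\log(1/r_k)=o(2^k).\end{equation}

We claim that for large $k$,
\begin{equation}\label{far}T^px=x\text{ and }1\leq p<G_k\quad\Longrightarrow\quad\max_{0\leq i<p}d(T^ix,Z)>r_k.\end{equation}
Suppose the orbit of $x$ stays within distance $r_k$ of $Z$. For each $i\geq0$ there is a unique symbol $a_i$ with $d(T^ix,Z_{a_i})\leq\eta$, and the sequence $(a_i)$ has period $p$. Given $i$, take $y\in Y$ with $d(T^ix,\iota(y))\leq r_k$. For $0\leq j<n_k$ we have $d(T^{i+j}x,\iota(\sigma^jy))\leq\eta$, and so $a_{i+j}=y_j$. Thus $(a_i)$ defines a periodic point of $Y^{(n_k)}$, and $p\geq g_Y(n_k)$. By \eqref{girth-large}, this proves \eqref{far}.

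Choose functions $\chi_k$ with values in $[0,1]$ that vanish on $Z$ and equal $1$ where $d(\cdot,Z)\geq r_k$. In general we take $\chi_k=\min\{1,d(\cdot,Z)/r_k\}$, whose Lipschitz constant is at most $1/r_k$. In the smooth cases we instead mollify the indicator function of $\{d(\cdot,Z)\geq r_k/2\}$ in a fixed finite atlas, at a scale that is a small multiple of $r_k$. This gives $C^\infty$ functions $\chi_k$ on the manifold with $\|\chi_k\|_{C^s}\leq C_sr_k^{-s}$ for all integers $s\geq0$, where $C_s$ is independent of $k$. Define
\[f=-\sum_{k=0}^\infty\exp(-2^{k-2})\chi_k.\]
By \eqref{rk}, the series converges in the Lipschitz norm, and in every $C^s$ norm in the smooth cases. We have $f=0$ on $Z$ and $f<0$ elsewhere. Hence $\beta(f)=0$, and the unique invariant probability measure on $Z$ is the only maximizing measure.

Let $N$ be large. There is nothing to prove if $\varepsilon_N=0$. Otherwise, take $k$ with
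\[\exp(-2^k)<\varepsilon_N\leq\exp(-2^{k-1}).\]
Then $k$ is large and $N<G_k$. From \eqref{rk} and \eqref{far} we get
\[\delta_N(Z)\geq r_k\geq\exp(-2^{k-1})\geq\varepsilon_N.\]
By \eqref{far} again, every periodic orbit of period at most $N$ contains a point at which $\chi_k=1$. Therefore
\[E_N(f)\geq\frac{\exp(-2^{k-2})}{N}\geq\frac{\sqrt{\varepsilon_N}}{N}\geq\varepsilon_N,\]
where the last inequality follows from lemma~\ref{computational}(a).
\end{proof}

\section{Rate of approximation for Lyapunov exponents}
In section~\ref{gap-sec} we introduce a gap condition on cocycles, and define good times. We close up orbits at good times in section~\ref{close-sec}, and deduce that the gap condition makes all products bounded. In section~\ref{scalar-sec} we replace the cocycle by a real-valued function on a smaller subshift. Theorem~\ref{cocycle-thm} is proved in section~\ref{last-sec}.

\subsection{Gap condition and good times}\label{gap-sec}
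Until the end of section~\ref{scalar-sec}, let $\Sigma$ be a two-sided subshift of finite type, and let $B$ be a matrix-valued map on $\Sigma$ that is H\"older with exponent $\theta>0$ and satisfies
\begin{equation}\label{gap}\beta(B)=0\quad\text{and}\quad\beta(\wedge^2B)<0.\end{equation}
Here $\wedge^2$ denotes the second exterior power, which is zero for $1\times1$ matrices. For sets of matrices this condition was considered by Morris \cite{Mor10b}.

Fix $\gamma>0$ with $\beta(\wedge^2B)<-\gamma$, and $\alpha>0$ with $6\alpha<\min\{\gamma,\theta\}$. The letter $C$ denotes positive constants that depend only on $\Sigma$, $B$ and these choices, and may change from line to line. By \eqref{gap}, there is $C_0\geq0$ such that for all $x\in\Sigma$ and $n\geq0$,
\begin{equation}\label{apriori}\|B^n(x)\|\leq e^{C_0+\alpha n}\quad\text{and}\quad\|\wedge^2B^n(x)\|\leq Ce^{-\gamma n}.\end{equation}

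By a {\it trajectory} we mean a triple $(x,v,n)$ of a point $x\in\Sigma$, a unit vector $v$ and an integer $n\geq1$ with $B^n(x)v\neq0$. For $0\leq k\leq n$ put
\[a_k=\log\|B^k(x)v\|\quad\text{and}\quad v_k=e^{-a_k}B^k(x)v.\]
By \eqref{apriori},
\begin{equation}\label{up}a_t-a_s\leq C_0+\alpha(t-s)\quad\text{for }0\leq s\leq t\leq n.\end{equation}
An interval $[s,t]\subset[0,n]$ with integer endpoints $s<t$ is {\it bad} if
\[a_t-a_s<-C_0-\alpha(t-s).\]
An integer $i\in\{0,\ldots,n-1\}$ is {\it good} if $[i,i+1]$ is contained in no bad interval. Good integers are a two-sided variant of the times in Pliss' lemma \cite{Pli72}.

\begin{lemma}\label{good-lem}
For every $J\geq2$ there is $H>0$ such that any trajectory with $a_n>H$ has good integers $j_1<\cdots<j_J$ with $a_{j_{l+1}}\geq a_{j_l}+2$ for $1\leq l<J$.
\end{lemma}

\begin{proof}
Let $[s,t]$ be a connected component of the union of the bad intervals. Take a minimal cover of $[s,t]$ by bad intervals, and number its members from left to right. The odd-numbered members are pairwise disjoint, and so are the even-numbered ones. One of these two families, say with $q$ members, has total length at least $(t-s)/2$. Its complement in $[s,t]$ consists of at most $q+1$ intervals, to which we apply \eqref{up}. This gives
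\[a_t-a_s\leq-qC_0-\frac{\alpha(t-s)}{2}+(q+1)C_0+\frac{\alpha(t-s)}{2}=C_0.\]

Put $K=2C_0+\alpha$ and $H=(J+1)(K+2)$, and suppose $a_n>H$. Since $a_0=0$ and $H>C_0$, good integers exist. Denote them by $i_1<\cdots<i_m$. Each of the intervals $[0,i_1]$, $[i_l+1,i_{l+1}]$ and $[i_m+1,n]$ is either a point or a component as above. Together with \eqref{up}, this shows that the list
\[a_0,\ a_{i_1},\ \ldots,\ a_{i_m},\ a_n\]
increases by at most $K$ at each step. For $1\leq l\leq J$, the first term of the list that exceeds $l(K+2)$ is therefore at most $l(K+2)+K$. It is neither the first nor the last term, so it equals $a_{j_l}$ for a good integer $j_l$. These integers have the required properties.
\end{proof}

\subsection{Closing orbits at good times}\label{close-sec}
Let $(x,v,n)$ be a trajectory. Let $R$ be an integer larger than the lengths of the forbidden words defining $\Sigma$, and let $i<j$ be good integers with
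\begin{equation}\label{return}d(\sigma^ix,\sigma^jx)\leq e^{-R}.\end{equation}
Let $y$ be the sequence of period $p=j-i$ with $y_k=x_k$ for $i\leq k<j$. By \eqref{return}, $y_k=x_k$ for $i-R<k<j+R$. Hence $y\in\Sigma$ and
\begin{equation}\label{shadow}d(\sigma^kx,\sigma^ky)\leq e^{-R-\tau(k)}\quad\text{for }i\leq k\leq j,\end{equation}
where $\tau(k)=\min\{k-i,j-k\}$. Put
\[Q=e^{a_i-a_j}B^p(\sigma^ix)\quad\text{and}\quad Q'=e^{a_i-a_j}B^p(\sigma^iy).\]

\begin{lemma}\label{close-lem}
We have $\|Q\|\leq C$ and $\|Q'-Q\|\leq Ce^{-\theta R}$.
\end{lemma}

\begin{proof}
Let $i\leq s\leq t\leq j$. Since $i$ is good, $a_t-a_i\geq-C_0-\alpha(t-i)$. Combining this with \eqref{up} for $a_s-a_i$ gives
\[a_s-a_t\leq2C_0+2\alpha(s-i)+\alpha(t-s).\]
Since $j$ is good, $a_{j+1}-a_s\geq-C_0-\alpha(j+1-s)$. Combining this with \eqref{up} for $a_{j+1}-a_t$ gives $a_s-a_t\leq2C_0+2\alpha(j+1-s)$. Hence
\begin{equation}\label{tempered}e^{a_s-a_t}\leq Ce^{2\alpha\tau(s)+\alpha(t-s)}.\end{equation}

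Put $L_k=e^{a_k-a_{k+1}}B(\sigma^kx)$, so that $L_kv_k=v_{k+1}$. Write $L(s,t)=L_{t-1}\cdots L_s$, which is the identity if $s=t$. We claim that
\begin{equation}\label{partial}\|L(s,t)\|\leq Ce^{4\alpha\tau(s)}\quad\text{for }i\leq s\leq t\leq j.\end{equation}
Let $u$ be a unit vector. For $s\leq k\leq t$ put $u_k=L(s,k)u$, and let $u_k^\perp$ denote the component of $u_k$ orthogonal to $v_k$. By \eqref{apriori},
\[\|u_k^\perp\|=\|u_k\wedge v_k\|\leq\|\wedge^2L(s,k)\|\leq Ce^{-\gamma(k-s)}e^{2(a_s-a_k)}.\]
The map $L_k$ preserves the length of multiples of $v_k$, and $\|L_k\|\leq Ce^{a_k-a_{k+1}}$. So for $s\leq k<t$, \eqref{tempered} yields
\[\begin{split}\|u_{k+1}\|-\|u_k\|\leq\|L_k\|\|u_k^\perp\|&\leq Ce^{-\gamma(k-s)}e^{a_s-a_k}e^{a_s-a_{k+1}}\\
&\leq Ce^{4\alpha\tau(s)}e^{-(\gamma-2\alpha)(k-s)}.\end{split}\]
Summing over $k$ proves \eqref{partial}. Since $Q=L(i,j)$ and $\tau(i)=0$, we get $\|Q\|\leq C$.

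Next put $\Delta_k=e^{a_k-a_{k+1}}(B(\sigma^ky)-B(\sigma^kx))$, so that
\[Q'=(L_{j-1}+\Delta_{j-1})\cdots(L_i+\Delta_i).\]
By \eqref{shadow}, \eqref{tempered}, \eqref{partial} and $\tau(k+1)\leq\tau(k)+1$, for $i\leq k<t\leq j$ we have
\[\|L(k+1,t)\Delta_k\|\leq\zeta_k:=Ce^{-\theta R}e^{-(\theta-6\alpha)\tau(k)}.\]
Expanding the product, $Q'-Q$ is the sum over all $q\geq1$ and all $i\leq k_1<\cdots<k_q<j$ of the matrices
\[L(k_q+1,j)\Delta_{k_q}\cdots L(k_1+1,k_2)\Delta_{k_1}L(i,k_1).\]
Since $\|L(i,k_1)\|\leq C$ by \eqref{partial}, we obtain
\[\|Q'-Q\|\leq C\left(\prod_{k=i}^{j-1}(1+\zeta_k)-1\right).\]
The function $\tau$ takes each value at most twice, so $\sum_k\zeta_k\leq Ce^{-\theta R}$. The second inequality of the lemma follows.
\end{proof}

The next proof uses a pigeonhole argument of the kind found in Elsner's proof \cite{Els95} of the Berger--Wang formula.

\begin{prop}\label{bounded}
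We have $\sup\{\|B^n(x)\|\colon x\in\Sigma,\ n\geq0\}<\infty$.
\end{prop}

\begin{proof}
Suppose not. Then there are trajectories with $a_n$ arbitrarily large. The product of $\Sigma$ and the unit sphere is compact. So by lemma~\ref{good-lem} and the pigeonhole principle, for each large $R$ there are a trajectory and good integers $i<j$ satisfying \eqref{return} and
\[a_j-a_i\geq2,\qquad\|v_i-v_j\|\leq e^{-R}.\]
Let $y$, $Q$ and $Q'$ be as above. Since $\sigma^py=y$ and $\beta(B)=0$, we have $\rho(B^p(\sigma^iy))\leq1$, and thus $\rho(Q')\leq e^{-2}$. On the other hand $Qv_i=v_j$, and lemma~\ref{close-lem} gives
\[\|Q'\|\leq C\quad\text{and}\quad\|Q'v_i-v_i\|\leq Ce^{-\theta R}+e^{-R}.\]
Let $R\to\infty$ along a subsequence for which $Q'$ and $v_i$ converge. The limit matrix has $1$ as an eigenvalue. By continuity of the spectral radius, it also has spectral radius at most $e^{-2}$, a contradiction.
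\end{proof}

\subsection{Reduction to a real-valued function}\label{scalar-sec}
We need an elementary form of the avalanche principle of Goldstein and Schlag \cite{GS01}.

\begin{lemma}\label{avalanche}
For square matrices $U$, $V$, $W$ of the same size, we have
\[\bigl|\|UVW\|\|V\|-\|UV\|\|VW\|\bigr|\leq3\|U\|\|W\|\|\wedge^2V\|.\]
\end{lemma}

\begin{proof}
By the singular value decomposition, $V=V_1+V_2$, where $V_1$ has rank at most one, $\|V_1\|=\|V\|$ and $\|V\|\|V_2\|=\|\wedge^2V\|$. The rank condition gives $\|UV_1W\|\|V\|=\|UV_1\|\|V_1W\|$. Replacing the three occurrences of $V_1$ by $V$, one at a time, produces an error of at most $\|U\|\|W\|\|V\|\|V_2\|$ each time.
\end{proof}

The next proposition plays the role of the dominated splittings in \cite{BG19,Mor10a}; compare also \cite{BGo09}. We give a direct proof, which does not require invertibility.

\begin{prop}\label{scalar}
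There are a subshift of finite type $\Sigma'\subset\Sigma$ and a H\"older function $\varphi\colon\Sigma'\to\mathbb R$ such that $\beta(\varphi)=0$ and
\[\bigl|\log\|B^n(y)\|-S_n\varphi(y)\bigr|\leq C\quad\text{for all }y\in\Sigma'\text{ and }n\geq1.\]
\end{prop}

\begin{proof}
\noindent{\bf Step~1: construction of $\Sigma'$.}
Let $M\geq1$ denote the supremum in proposition~\ref{bounded}. Since $\beta(B)=0$, for each $n$ there is $x^{(n)}\in\Sigma$ with $\|B^{2n}(x^{(n)})\|\geq1$. Any block of consecutive factors in this product has norm at least $M^{-2}$. Taking an accumulation point of $\sigma^nx^{(n)}$, we see that the closed invariant set
\[Z=\{z\in\Sigma\colon\|B^k(\sigma^lz)\|\geq M^{-2}\text{ for all }k\geq0,\ l\in\mathbb Z\}\]
is non-empty.

Put $c=M^{-2}/2$. By \eqref{apriori}, we can fix $\ell\geq1$ so large that $\delta=\max_{x}\|\wedge^2B^\ell(x)\|$ satisfies $12M^2\delta\leq c^2$, and $c/(2M)\geq e^{-\alpha\ell}$. By continuity, for a sufficiently large $m$ the set $\Sigma'=Z^{(m)}$ is contained in $\Sigma$ and satisfies
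\[\|B^k(y)\|\geq c\quad\text{for all }y\in\Sigma'\text{ and }0\leq k\leq2\ell.\]

Let $y\in\Sigma'$ and put $p_q=\|B^{q\ell}(y)\|$. We show by induction that $p_{q+1}\geq cp_q/(2M)$ for all $q\geq0$. This is clear for $q=0$. For $q\geq1$, apply lemma~\ref{avalanche} to $U=B^\ell(\sigma^{q\ell}y)$, $V=B^\ell(\sigma^{(q-1)\ell}y)$ and $W=B^{(q-1)\ell}(y)$. Using the induction hypothesis, we get
\[Mp_{q+1}\geq cp_q-3M\delta p_{q-1}\geq\left(c-\frac{6M^2\delta}{c}\right)p_q\geq\frac c2p_q,\]
as claimed. Hence $p_q\geq e^{-\alpha q\ell}$. Since $p_q\leq M\|B^k(y)\|$ for $q=\lceil k/\ell\rceil$, it follows that
\begin{equation}\label{lower-norm}\|B^k(y)\|\geq C^{-1}e^{-\alpha k}\quad\text{for all }y\in\Sigma'\text{ and }k\geq0.\end{equation}

\noindent{\bf Step~2: construction of $\varphi$.}
For $y\in\Sigma'$ and $k\geq0$ put
\[\varphi_k(y)=\log\|B^{k+1}(\sigma^{-k}y)\|-\log\|B^k(\sigma^{-k}y)\|.\]
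With $U=B(y)$, $V=B^k(\sigma^{-k}y)$ and $W=B(\sigma^{-k-1}y)$, we have
\[\varphi_{k+1}(y)-\varphi_k(y)=\log(\|UVW\|\|V\|)-\log(\|UV\|\|VW\|).\]
Both numbers in parentheses are at least $C^{-1}e^{-2\alpha k}$ by \eqref{lower-norm}. They differ by at most $Ce^{-\gamma k}$ by lemma~\ref{avalanche} and \eqref{apriori}. Hence $\varphi_k$ converges to a function $\varphi$, with
\begin{equation}\label{phi-conv}\sup_{\Sigma'}|\varphi-\varphi_k|\leq Ce^{-(\gamma-2\alpha)k}.\end{equation}

Let $y,y'\in\Sigma'$ satisfy $d(y,y')\leq e^{-2k}$. Then $\|B(\sigma^{-l}y)-B(\sigma^{-l}y')\|\leq Ce^{-\theta k}$ for $0\leq l\leq k$. Changing one factor at a time and using proposition~\ref{bounded}, we see that the products in $\varphi_k(y)$ differ from those in $\varphi_k(y')$ by at most $C(k+1)e^{-\theta k}$ in norm. By \eqref{lower-norm} and \eqref{phi-conv},
\[|\varphi(y)-\varphi(y')|\leq C(k+1)e^{-(\theta-\alpha)k}+Ce^{-(\gamma-2\alpha)k}.\]
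So $\varphi$ is H\"older.

Finally, $\log\|B^n(y)\|=\sum_{k=0}^{n-1}\varphi_k(\sigma^ky)$, and \eqref{phi-conv} gives the inequality in the statement. Since $\|B^n\|\leq M$ on $\Sigma'$ and $\|B^n\|\geq M^{-2}$ on $Z\subset\Sigma'$, this inequality implies $\beta(\varphi)=0$.
\end{proof}

\subsection{Proof of theorem~\ref{cocycle-thm}}\label{last-sec}
Let $\pi\colon\Sigma\to X$ be as in (H1). The map $A\circ\pi$ is H\"older, $\beta(A\circ\pi)=\beta(A)$ and $E_N(A)\leq E_N(A\circ\pi)$. So we may assume $X=\Sigma$. Multiplying $A$ by a positive constant, we may also assume $\beta(A)=0$.

We have $\beta(\wedge^qA)\leq0$ for $0\leq q\leq D+1$, where $\wedge^0A=1$ and $\wedge^{D+1}A=0$. Let $q\in\{1,\ldots,D\}$ be the largest integer with $\beta(\wedge^qA)=0$, and put $B=\wedge^qA$. This map is H\"older. If a $D\times D$ matrix $L$ has singular values $s_1\geq\cdots\geq s_D$ and $q<D$, then the two largest singular values of $\wedge^qL$ are $s_1\cdots s_q$ and $s_1\cdots s_{q-1}s_{q+1}$. Hence
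\[\|\wedge^2(\wedge^qL)\|=\|\wedge^{q-1}L\|\|\wedge^{q+1}L\|,\]
and for $q=D$ both sides vanish. It follows that
\[\beta(\wedge^2B)\leq\beta(\wedge^{q-1}A)+\beta(\wedge^{q+1}A)<0.\]
Thus $B$ satisfies \eqref{gap}. Take $\Sigma'$ and $\varphi$ from proposition~\ref{scalar}.

Let $y\in\Sigma'$ satisfy $\sigma^py=y$. Proposition~\ref{scalar} and Gelfand's formula give
\[S_p\varphi(y)=\log\rho(B^p(y))\leq q\log\rho(A^p(y)),\]
where the inequality holds because each eigenvalue of $\wedge^qA^p(y)$ is a product of $q$ eigenvalues of $A^p(y)$. Since $\beta(\varphi)=\beta(A)=0$, we obtain
\[0\leq E_N(A)\leq\frac1qE_N(\varphi)\]
as soon as $\Sigma'$ has a periodic point of period at most $N$. Here $E_N(\varphi)$ is computed in $\Sigma'$. The system $(\Sigma',\sigma)$ satisfies (H1), which is the only hypothesis used in the proof of theorem~\ref{mainthm}(a). Hence $(E_N(\varphi))$ is admissible, and so is $(E_N(A))$ by lemma~\ref{computational}(b). \qed

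\appendix
\section{}

\subsection{Proof of lemma~\ref{computational}}\label{compute-s}
Put $t_N=\log(1/\varepsilon_N)$, which is non-decreasing and may be infinite. Increasing $N_0$ changes $\log G_k$ by a bounded amount, so we may assume $t_N\geq1$ for all $N\geq N_0$. For such $N$ we have $N<G_k$ if and only if $2^k>t_N$, and
\[\frac{1}{t_N}\leq\sum_{k\colon2^k>t_N}2^{-k}\leq\frac{2}{t_N}.\]
Dividing by $N$, summing over $N$ and exchanging the order of summation gives
\[\sum_{N\geq N_0}\frac{1}{Nt_N}\leq\sum_{k=0}^\infty2^{-k}\sum_{N_0\leq N<G_k}\frac1N\leq\sum_{N\geq N_0}\frac{2}{Nt_N}.\]
The inner sum in the middle differs from $\log G_k$ by a bounded amount. This proves the equivalence.

Now let $(\varepsilon_N)$ be admissible. For large $N$ we have
\[\frac{\log N}{3t_N}\leq\sum_{\sqrt N\leq j\leq N}\frac{1}{jt_j},\]
and the right-hand side tends to $0$. This proves (a). In (b) we have $\log(1/\varepsilon_N')\geq\theta t_N/2$ for large $N$, which suffices.

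For (c), choose integers $k_1<k_2<\cdots$ with $k_j\geq2j$ and $\sum_{k\geq k_j}2^{-k}\log G_k\leq4^{-j}$. Put $\kappa(k)=k$ for $k<k_1$, and $\kappa(k)=k-j$ for $k_j\leq k<k_{j+1}$. Then $k/2\leq\kappa(k)\leq k$, $k-\kappa(k)\to\infty$ and
\[\sum_{k\geq k_1}2^{-\kappa(k)}\log G_k\leq\sum_{j=1}^\infty2^j4^{-j}<\infty,\]
as required. \qed

\subsection{Proof of corollary~\ref{rate-cor}}
If (a) failed, then $\log(1/E_N(f))<K\log N\log\log N$ for all large $N$. Since $\sum_N1/(N\log N\log\log N)$ diverges, this would contradict theorem~\ref{mainthm}(a). The same argument gives the last assertion of corollary~\ref{jsr-cor}.

The series $\sum_N1/(N\log N(\log\log N)^{1+\eta})$ converges, so (b) follows from theorem~\ref{mainthm}(b).

For (c), choose integers $1=N_0<N_1<N_2<\cdots$ so that $(a_{N_j})_{j\geq1}$ is decreasing and $\log(1/a_{N_j})\geq2^j\log N_j$ for $j\geq1$. Put $\varepsilon_N=a_{N_j}$ for $N_{j-1}<N\leq N_j$. Then
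\[\sum_{N\geq2}\frac{1}{N\log(1/\varepsilon_N)}\leq\sum_{j=1}^\infty\frac{\log N_j}{\log(1/a_{N_j})}\leq1.\]
Theorem~\ref{mainthm}(b) gives a Lipschitz function $f$ with $E_{N_j}(f)\geq a_{N_j}$ for all large $j$. \qed

\end{document}
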